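\documentclass[12pt]{amsart}
\usepackage{latexsym,amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}

\begin{document}

\title[Volume comparison and rigidity]{Volume comparison and rigidity of complex and quaternionic hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed complex or quaternionic hyperbolic manifold of sufficiently large dimension, and let $X$ be a closed manifold of the same dimension whose Ricci curvature is bounded below by that of $M$. We prove that every map $f:X\to M$ satisfies $\Vol(X)\geq|\deg f|\Vol(M)$, with equality only if $f$ is homotopic to a Riemannian covering. No K\"ahler or spin condition is imposed on $X$. The result holds for a class of negatively curved Einstein targets, and it gives a sharp volume comparison for complete manifolds that are complex or quaternionic hyperbolic near infinity.
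\end{abstract}

\maketitle

\section{Introduction}

Real hyperbolic geometry is rigid under a lower bound on the Ricci curvature. An asymptotically hyperbolic $n$-manifold with $\Ric\geq-(n-1)g$ and round conformal infinity is hyperbolic space, provided its curvature decays fast enough. Versions of this are due to Shi and Tian \cite{ST}, Dutta and Javaheri \cite{DJ}, Hu, Qing and Shi \cite{HQS}, and Li, Qing and Shi \cite{LQS}. For closed manifolds, Besson, Courtois and Gallot \cite{BCG} showed that a hyperbolic metric has the least volume among all metrics with the same Ricci lower bound.

These theorems all use the Bishop--Gromov inequality, whose equality case is constant curvature. Their proofs therefore cannot give a sharp result for any other Einstein metric. It is natural to ask whether such metrics are extremal nonetheless, and the first ones to test are the remaining symmetric spaces of negative curvature.

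Let $Y$ be complex or quaternionic hyperbolic space of real dimension $n$, with sectional curvature in $[-4,-1]$. Put $\ell=2$ or $\ell=4$ respectively. The Ricci curvature of $Y$ is $-\lambda$, where $\lambda=n-1+3(\ell-1)$. Let $M$ be a closed quotient of $Y$, and let $f:X\to M$ be a map from a closed $n$-manifold with $\Ric\geq-\lambda g$. The entropy inequality of \cite{BCG} and Bishop's inequality give
$$
\Vol(X)\geq\Big(\frac{(n+\ell-2)^2}{(n-1)\lambda}\Big)^{n/2}|\deg f|\,\Vol(M).
$$
The factor is less than $1$, and it tends to $e^{-(\ell-1)/2}$ as $n\to\infty$. Our main result removes it in all large dimensions.

\begin{theo}\label{main}
There is $n_0$ with the following property. Let $M$ be a closed oriented complex or quaternionic hyperbolic manifold of real dimension $n\geq n_0$. Let $(X,g)$ be a closed connected oriented $n$-manifold with $\Ric\geq-\lambda g$, and let $f:X\to M$ be continuous. Then
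\begin{equation}\label{maininequality}
\Vol(X)\geq|\deg f|\,\Vol(M).
\end{equation}
Equality holds if and only if $f$ is homotopic to a Riemannian covering.
\end{theo}

In particular, the locally symmetric metric is the unique minimizer of volume among the metrics on $M$ with $\Ric\geq-\lambda g$, and hence among the Einstein metrics with this constant. In the noncompact setting we obtain the following.

\begin{coro}\label{noncompact}
Let $Y$ be as above, with $n\geq n_0$. Let $(X,g)$ be a complete connected orientable manifold with $\Ric\geq-\lambda g$. Suppose that the exterior of a smooth compact domain $\Omega\subset X$ is isometric to the exterior of a ball $B\subset Y$. Then $\Vol(\Omega)\geq\Vol(B)$, and equality implies that $X$ is isometric to $Y$.
\end{coro}

The proof makes little use of symmetry. For a point $p$ of a Cartan--Hadamard manifold we write $\varrho_p=\log\cosh d(\cdot,p)$.

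\begin{defi}\label{regular}
Let $b\geq1$. A closed connected oriented Einstein manifold $(M^n,g_0)$ with $\Ric=-\lambda g_0$ is called $b$-regular if
\begin{enumerate}
\item its sectional curvature is at most $-1$, and $\lambda\leq\frac75n$;
\item on its universal cover, $|\nabla_a\nabla\varrho_p|\leq b$ and $|\nabla^2_{a,a}\nabla\varrho_p|\leq b$ for all points $p$ and all unit vectors $a$.
\end{enumerate}
\end{defi}

\begin{theo}\label{general}
For every $b$ there is $n_0(b)$ such that the conclusion of Theorem \ref{main} holds for every $b$-regular $M$ of dimension $n\geq n_0(b)$.
\end{theo}

The sharp results known to us for complex hyperbolic models need extra structure. Yau's Schwarz lemma \cite{Y} concerns holomorphic maps from K\"ahler manifolds. The rigidity theorems of Herzlich \cite{He} and of Boualem and Herzlich \cite{BoH} concern K\"ahler metrics. LeBrun \cite{L1} proved the volume inequality for metrics on a complex hyperbolic surface, even under a scalar curvature bound, by Seiberg--Witten theory; see also the survey \cite{L2}. To our knowledge, \eqref{maininequality} was not known for any complex or quaternionic hyperbolic manifold of real dimension greater than four.

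Our result has limits. The number $n_0$ is computable but very large, so low dimensions and the Cayley plane are not covered. We also do not decide whether strict inequality can occur in Corollary \ref{noncompact}.

The proof starts from the Bochner formula of Eells and Sampson \cite{ES}, applied to the \emph{sum of the singular values} of the differential of a harmonic map. This bounds the Jacobian by $1$, except that it fails where the differential is large and nearly of rank one. To prevent that, we tie the harmonic map to a barycenter map by a weak restoring force. Where the barycenter degenerates, we use the barycenter map itself, since its Jacobian is small there. The force produces an error, which we remove by iterating the construction.

Several ingredients are borrowed. The barycenter map and its Jacobian estimate follow \cite{BCG}, with the heat kernel in place of exponential weights. Iterated barycenters appear in Jost's work \cite{J}. The gradient estimate is in the style of Cheng \cite{C}. The convexity of the distance between two maps is used as in \cite{SY} and \cite{BH}.

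Section 2 contains the Bochner inequality and the estimates for the barycenter map. The restrained harmonic map is constructed in \S3, and the iteration is carried out in \S4. The theorems are proved in \S5.

\section{Basic estimates}

We first check that Theorem \ref{main} is a special case of Theorem \ref{general}.

\begin{lemm}\label{symmetric}
Closed oriented complex and quaternionic hyperbolic manifolds of dimension $n\geq20$ are $16$-regular.
\end{lemm}

\begin{proof}
Condition (1) is clear. Let $J_1,\dots,J_{\ell-1}$ be the local complex structures, and put $\xi=\nabla\varrho_p$, so that $|\xi|<1$. The principal curvatures of a sphere of radius $r$ are $\coth r$ and $2\coth2r$. This gives
$$
\nabla_a\xi=a-\langle\xi,a\rangle\xi+\sum_\alpha\langle J_\alpha\xi,a\rangle J_\alpha\xi .
$$
Hence $|\nabla_a\xi|\leq2|a|$. Since $\sum J_\alpha\otimes J_\alpha$ is parallel, a second differentiation gives $|\nabla^2_{a,a}\xi|\leq4\ell|a|^2$.
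\end{proof}

From now on $M$ is $b$-regular with universal cover $Y$, and $X$, $f$ are as in Theorem \ref{main}. Note that $n-1\leq\lambda\leq\frac75n$. \emph{The letters $C$ and $c$ denote positive constants that depend only on $b$, and $n$ is always assumed to be large in terms of $b$.}

We fix a lift $\tilde X\to Y$ of $f$ to the universal covers. By a \emph{map} we mean a map $\tilde X\to Y$ with the same equivariance. It descends to a map $X\to M$ homotopic to $f$. The distance between two maps is a function on $X$, and we identify functions on $X$ with their lifts.

For a map $u$, let $\sigma_1\geq\dots\geq\sigma_n\geq0$ be the singular values of $du$. We write
$$
F(u)=\sum\sigma_i,\qquad J(u)=\prod\sigma_i,\qquad|du|^2=\sum\sigma_i^2,\qquad\tau(u)=\tr\nabla du.
$$
Then $|\deg f|\Vol(M)\leq\int_XJ(u)$, and
\begin{equation}\label{amgm}
J(u)=\exp\Big(F(u)-n-\sum(\sigma_i-1-\log\sigma_i)\Big)\leq e^{F(u)-n}.
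\end{equation}

For a continuous function $\Phi$, the inequality $\Delta\Phi\geq h$ at $x$ will mean that $\Phi$ is touched from below at $x$ by a $C^2$ function whose Laplacian at $x$ is at least $h(x)$. It implies $h(x)\leq0$ if $x$ is a local maximum. If it holds on all of $X$ and $h$ is continuous, then $\int_Xh\leq0$. Indeed, otherwise there is a smooth $\phi$ with $\Delta\phi<h$, and a maximum point of $\Phi-\phi$ gives a contradiction.

Let $\psi(y,y')=\frac12d^2$, where $d=d(y,y')$. Let $P$ be parallel transport from $y'$ to $y$, and let $\perp$ denote the component orthogonal to the joining geodesic. Jacobi field comparison (cf.\ \cite{SY}) shows that the Hessian of $\psi$ on $Y\times Y$, evaluated on a vector $(a,a')$, satisfies
\begin{equation}\label{hesspsi}
\nabla^2\psi\geq|a-Pa'|^2,\qquad\nabla^2\psi\geq d\tanh\tfrac d2\,\big(|a^\perp|^2+|a'^\perp|^2\big).
\end{equation}
It also shows that the derivative of $\nabla_y\psi=-\exp_y^{-1}y'$ along $(a,a')$ is $Aa-A'a'$, where
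\begin{equation}\label{AA}
\langle Aa,a\rangle\geq|a|^2+(d-1)_+|a^\perp|^2,\qquad|A'a'|\leq|a'|.
\end{equation}

The next lemma is the source of the sharp constant.

\begin{lemm}\label{bochner}
Let $u$ be $C^3$ near $x$, and put $F=F(u)$. Choose orthonormal bases $e_i$, $\varepsilon_i$ with $du(e_i)=\sigma_i\varepsilon_i$ at $x$, and put $T=\sum_i\langle\nabla_{e_i}\tau(u),\varepsilon_i\rangle$. Then $\Delta F\geq T-\lambda F$ at $x$. If $F\geq n/4$ and $\sigma_1\leq n/25$ at $x$, then
$$
\Delta F\geq T+2\lambda(F-n).
$$
\end{lemm}

\begin{proof}
Extend both bases by parallel transport along the geodesics from $x$. Their first derivatives and Laplacians vanish at $x$, and $\sum\langle du(e_i),\varepsilon_i\rangle$ touches $F$ from below at $x$. By the Bochner formula for $du$, the Laplacian of this function at $x$ is
$$
T+\sum_i\sigma_i\Ric(e_i,e_i)+Q,\qquad Q=\sum_{i\neq j}(1+t_{ij})\sigma_i\sigma_j^2 .
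$$
Here $-1-t_{ij}$ is the sectional curvature of $\varepsilon_i\wedge\varepsilon_j$. Thus $t_{ij}=t_{ji}\geq0$, and the first assertion follows.

Since $M$ is Einstein, $\sum_{j\neq i}t_{ij}=\kappa:=\lambda-n+1$ for each $i$. Write $\sigma_i=m(1+\alpha_i)$ with $m=F/n$, and let $D=\sum\alpha_i^2$. Then $\sum\alpha_i=0$, and so
$$
\sum_{i\neq j}(1+\alpha_i)(1+\alpha_j)^2=n(n-1)+(n-3)D-\sum\alpha_i^3 .
$$
Because $1+\alpha_i\geq0$, we also have
$$
(1+\alpha_i)(1+\alpha_j)^2\geq1+\alpha_i+2\alpha_j-\alpha_i^2-\alpha_j^2.
$$
Multiplied by $t_{ij}$ and summed, the right side gives $\kappa(n-2D)$. Therefore
$$
m^{-3}Q\geq n\lambda+(n-3-2\kappa-\alpha_1)D .
$$
Now $\kappa\leq\frac25n+1$ and $\alpha_1\leq4\sigma_1\leq\frac4{25}n$, so the coefficient of $D$ is nonnegative. It follows that
$$
Q-\lambda F\geq\lambda n(m^3-m)\geq2\lambda n(m-1)=2\lambda(F-n).\qedhere
$$
\end{proof}

We turn to the barycenter map. Let $P_t=e^{t\Delta}$ be the heat semigroup of $\tilde X$. For $x\in\tilde X$ define a probability measure by
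$$
\E_x\phi=n\int_{1/n}^{2/n}P_t\phi(x)\,dt .
$$
The reverse Poincar\'e inequality \cite[Theorem 4.7.2]{BGL} states that if $\Ric\geq-\lambda g$ and $\phi$ is bounded, then
$$
|\nabla P_t\phi|^2\leq\frac{\lambda}{1-e^{-2\lambda t}}\big(P_t(\phi^2)-(P_t\phi)^2\big).
$$
Also $\Delta\E_x\phi=n(P_{2/n}\phi-P_{1/n}\phi)$. Hence
\begin{equation}\label{heat}
|\nabla\E_x\phi|^2\leq2n\,\E_x|\phi|^2,\qquad|\Delta\E_x\phi|\leq2n\sup|\phi| .
\end{equation}
These estimates hold equally for $\phi$ with values in a Euclidean space.

Let $v$ be a $C^1$ map. The Hessian comparison theorem gives $\nabla^2\varrho_p\geq g_0-d\varrho_p\otimes d\varrho_p>0$. Thus $y\mapsto\E_x[\varrho_{v(\cdot)}(y)]$ is proper and strictly convex. We denote its minimum point by $\bar v(x)$. Since $v$ is Lipschitz and the heat kernel has Gaussian decay, we may differentiate under the integral, and $\bar v$ is a smooth map.

Put $\xi(z,y)=\nabla\varrho_{v(z)}(y)$. At $y=\bar v(x)$ we have $\E_x\xi=0$, and we define
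$$
H=\E_x[\xi\otimes\xi],\qquad K=\E_x[\nabla\xi]\geq I-H .
$$
We fix the constants
$$
\rho=200b+1,\qquad\eta=\frac1{10\cosh^2(3\rho)} .
$$
The degeneration of the barycenter is measured by the smooth function
$$
s=\eta^{-1}\big(1-\tr H^2\big)
$$
on $X$.

\begin{prop}\label{barycenter}
\begin{enumerate}
\item On $\{s\geq\frac12\}$ we have $F(\bar v)\leq3n$ and
$$
|d\bar v|^2+|\tau(\bar v)|+|\nabla s|^2+|\Delta s|\leq Cn.
$$
\item On $\{\frac12\leq s\leq7\}$ we have $F(\bar v)\leq n/10$.
\item On $\{s\leq7\}$ we have $J(\bar v)\leq\frac14$.
\item If $\E_x$ gives mass at least $\frac9{10}$ to $\{z:d(v(z),v(x))\leq\rho\}$, then $d(\bar v(x),v(x))\leq2\rho$ and $s(x)\geq9$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mu=\mu_1\geq\dots\geq\mu_n\geq0$ be the eigenvalues of $H$. Their sum is less than $1$. So $\mu_j\leq\frac12$ for $j\geq2$, and $\mu^2\leq\tr H^2\leq\mu$. The latter gives
\begin{equation}\label{mus}
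\tfrac12\eta s\leq1-\mu\leq\eta s .
\end{equation}

Differentiating $\E_x\xi=0$ gives $K\,d\bar v=-L$, where $L$ is the derivative of $\E_x\xi$ in $x$ with $y$ fixed. By \eqref{heat}, applied to $\langle\xi,a\rangle$, we have $LL^*\leq2nH$. Thus $d\bar v=\sqrt{2n}\,K^{-1}H^{1/2}L'$ for some $L'$ of operator norm at most $1$.

The ordered eigenvalues of $K^{-1}$ are at most $(1-\mu_j)^{-1}$. The sum of the singular values of a product is at most the sum of the products of the ordered singular values. Therefore
$$
|d\bar v|^2\leq\frac{2n}{(1-\mu)^2},\qquad
F(\bar v)\leq\sqrt{2n}\sum_j\frac{\sqrt{\mu_j}}{1-\mu_j}\leq\frac{\sqrt{2n}}{1-\mu}+2\sqrt2\,n\sqrt{1-\mu}.
$$
Taking determinants and using the arithmetic--geometric mean inequality, we also get
$$
J(\bar v)\leq(2n)^{n/2}\prod_j\frac{\sqrt{\mu_j}}{1-\mu_j}\leq\sqrt{2n}\;3^{n-1}(1-\mu)^{(n-3)/2}.
$$
Since $7\eta<10^{-3}$, these estimates and \eqref{mus} prove (2), (3), and the bounds for $F(\bar v)$ and $|d\bar v|$ in (1).

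For the rest of (1), let $\omega(z,y)$ be either $\xi$ or $\xi\otimes\xi$, and put $W(x)=\E_x[\omega(\cdot,\bar v(x))]$. By Definition \ref{regular}, $\omega$ and its first two derivatives in $y$ along a unit vector are bounded by $C$. With $a_i=d\bar v(e_i)$,
$$
\Delta W=(\Delta\E_x)\omega+2\sum_i(\nabla_{e_i}\E_x)\nabla_{a_i}\omega+\sum_i\E_x\nabla^2_{a_i,a_i}\omega+\E_x\nabla_{\tau(\bar v)}\omega .
$$
On $\{s\geq\frac12\}$ the first and third terms are bounded by $Cn$. Pair the second term with a unit tensor $S$. The result is $2\sum\langle\nabla_{e_i}\E_x\phi,a_i\rangle$, where $\phi=\nabla_y\langle\omega,S\rangle$ is vector valued and $|\phi|\leq C$. By \eqref{heat} this is at most $C\sqrt n\,|d\bar v|\leq Cn$.

For $\omega=\xi$ we have $W=0$, so $|K\tau(\bar v)|\leq Cn$. Since $K\geq\eta/4$, this bounds $\tau(\bar v)$. For $\omega=\xi\otimes\xi$ we then get $|\Delta H|\leq Cn$, while $|\nabla H|^2\leq C(n+|d\bar v|^2)\leq Cn$. This proves (1).

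For (4), suppose that $d(\bar v(x),v(x))>2\rho$. Let $a$ be the unit vector at $\bar v(x)$ pointing away from $v(x)$. If $d(v(z),v(x))\leq\rho$, then $|\xi|\geq\tanh\rho$, and by triangle comparison $\xi$ makes an angle at most $\pi/6$ with $a$. Thus $\E_x\langle\xi,a\rangle\geq\frac9{10}\cdot\frac34-\frac1{10}>0$, which is a contradiction. So all these points $v(z)$ lie within $3\rho$ of $\bar v(x)$. Consequently
$$
\tr H^2\leq\tr H\leq\tfrac9{10}\tanh^2(3\rho)+\tfrac1{10}=1-9\eta .\qedhere
$$
\end{proof}

\section{Harmonic maps near the barycenter map}

Throughout this section a $C^1$ map $v$ is fixed, together with $\bar v$ and $s$. Choose a regular value $s_0\in(\frac12,1)$ of $s$, and let $U=\{s>s_0\}$. This set may be empty or all of $X$. Put $\delta_0=\frac12(2\rho+1)^2$. Let $\delta$ be a fixed smooth nondecreasing function of $s$ with
$$
\delta=-1\ \text{ for }s\leq6,\qquad\delta=\delta_0\ \text{ for }s\geq7 .
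$$
All cut-off functions of $s$ below are fixed independently of $n$. By Proposition \ref{barycenter}, their squared gradients and their Laplacians are bounded by $Cn$ on $U$.

For a map $u$ defined over $\bar U$, write $d=d(u,\bar v)$ and $\psi=\frac12d^2$, and put
$$
\omega=(\psi-\delta)_+,\qquad k=n^{5/4}\omega^{100}.
$$
We consider the Dirichlet problem
\begin{equation}\label{equation}
\tau(u)=k\,\nabla_y\psi\ \text{ in }U,\qquad u=\bar v\ \text{ on }\partial U .
\end{equation}
It is the Euler--Lagrange equation of $\int_U\big(\frac12|du|^2+\frac1{101}n^{5/4}\omega^{101}\big)$.

\begin{prop}\label{existence}
Problem \eqref{equation} has a solution $u\in C^3(\bar U)$. It satisfies $\psi\leq\delta_0+1$, so that $d\leq C$, $\omega\leq C$ and $|\tau(u)|\leq Cn^{5/4}$. Moreover $|du|^2\leq Cn^{5/4}$ on $\{s\geq2\}$.
\end{prop}

\begin{proof}
By \eqref{hesspsi} and Proposition \ref{barycenter}, a solution satisfies
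\begin{equation}\label{laplacepsi}
\Delta\psi\geq|du-P\,d\bar v|^2+kd^2-Cnd .
\end{equation}
Where $\psi\geq\delta_0+1$ we have $k\geq n^{5/4}$, and the right side is positive. Hence $\psi\leq\delta_0+1$.

The same argument applies to the gradient flow $\partial_tu=\tau(u)-k\nabla_y\psi$ with initial and boundary values $\bar v$. So the flow stays in the region $\psi\leq\delta_0+1$. There the force term and its first few derivatives are bounded. The target has negative curvature, so the arguments of Eells--Sampson \cite{ES} and Hamilton \cite{Ha} apply. The flow exists for all time, and it subconverges to a solution of \eqref{equation}.

For the gradient bound, put $k'=100n^{5/4}\omega^{99}$ and $V=du^*(\nabla_y\psi)$. Then $\nabla k=k'(V+V')$, where $|V'|\leq d\,|d\bar v|+|\nabla\delta|\leq C\sqrt n$. By \eqref{AA},
$$
\langle\nabla\tau(u),du\rangle\geq k\big(|du|^2-|du||d\bar v|\big)+k'\langle V+V',V\rangle\geq-Cn^{9/4}.
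$$
The Bochner formula therefore gives
$$
\tfrac12\Delta|du|^2\geq|\nabla du|^2-\lambda|du|^2-Cn^{9/4}.
$$
Let $\zeta(s)$ be a cut-off function that vanishes for $s\leq1$ and equals $1$ for $s\geq2$. Absorbing the cross term into $\zeta^2|\nabla du|^2$, we obtain
$$
\Delta(\zeta^2|du|^2)\geq-C_1n|du|^2-Cn^{9/4},\qquad C_1=C_1(b).
$$
By \eqref{laplacepsi} we have $\Delta\psi\geq\frac12|du|^2-Cn$. Thus $\Phi=\zeta^2|du|^2+2(C_1+1)n\psi$ satisfies
$$
\Delta\Phi\geq n|du|^2-Cn^{9/4}.
$$
It vanishes on $\partial U$. At an interior maximum we have $|du|^2\leq Cn^{5/4}$. Hence $\Phi\leq Cn^{5/4}$ everywhere.
\end{proof}

In particular $\sigma_1(du)\leq Cn^{5/8}$ on $\{s\geq2\}$, which is much less than Lemma \ref{bochner} requires. We now write $F=F(u)$. On $\{s\geq2\}$ we have $|\nabla k|\leq Cn^{15/8}\omega^{99}$, and $\sum\sigma_i|\varepsilon_i^\perp|^2\geq F-\sigma_1$. So by \eqref{AA} the quantity $T$ of Lemma \ref{bochner} satisfies
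\begin{equation}\label{T}
T\geq k\big(F+(d-1)_+(F-\sigma_1)-F(\bar v)\big)-Cn^{15/8}\omega^{99}.
\end{equation}

\begin{lemm}\label{collar}
We have $F<n/4$ on $\{3\leq s\leq5\}$.
\end{lemm}

\begin{proof}
On $\{2\leq s\leq6\}$ we have $\omega\geq1$, $k\geq n^{5/4}$ and $F(\bar v)\leq n/10$. Also $F\leq\sqrt n|du|\leq Cn^{9/8}$ there. Let $\zeta(s)\geq0$ vanish on $[3,5]$ and equal $1$ at $s=2$ and $s=6$. The function $\Phi=F-n^{6/5}\zeta$ is negative where $s=2$ or $s=6$.

If the lemma fails, then $\Phi$ has an interior maximum at which $F\geq n/4$. At that point Lemma \ref{bochner} and \eqref{T} give
$$
\Delta\Phi\geq k\Big(F-\frac n{10}-Cn^{5/8}\Big)-\lambda F-Cn^{11/5}\geq\Big(\frac12n^{5/4}-\lambda\Big)F-Cn^{11/5}.
$$
The right side is positive, which is a contradiction.
\end{proof}

\begin{lemm}\label{subsolution}
At points where $s\geq3$ and $F\geq n/4$,
\begin{equation}\label{laplaceF}
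\Delta F\geq2\lambda(F-n)+\tfrac1{10}nk-n^{-20}\omega .
\end{equation}
Consequently $F\leq n+1$ on $\{s\geq3\}$.
\end{lemm}

\begin{proof}
We claim that the bracket in \eqref{T} is at least $n/8$ wherever $k>0$. If $s\leq7$, this follows from $F(\bar v)\leq n/10$. If $s\geq7$, then $k>0$ forces $d>2\rho+1>400$, and the claim follows from $F-\sigma_1\geq n/5$ and $F(\bar v)\leq3n$.

Consider the last term of \eqref{T}. If $\omega\geq n^{-1/4}$, it is at most $Cn^{7/8}k\leq nk/40$ in absolute value. If $\omega\leq n^{-1/4}$, it is at most $Cn^{15/8-49/2}\omega\leq n^{-20}\omega$. Now \eqref{laplaceF} follows from Lemma \ref{bochner}. The last assertion follows from Lemma \ref{collar} and the maximum principle.
\end{proof}

Next we glue $u$ to $\bar v$. Let $a(s)\in[0,1]$ vanish for $s\leq3$ and equal $1$ for $s\geq\frac72$. Let $w(x)$ be the point with parameter $a$ on the geodesic $[0,1]\to Y$ from $\bar v(x)$ to $u(x)$, and let $w=\bar v$ outside $U$. Then $w$ is a $C^3$ map.

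The length of a Jacobi field in $Y$ is a convex function. So on $\{3\leq s\leq4\}$,
$$
F(w)\leq(1-a)F(\bar v)+aF(u)+d\,|\nabla a|\leq n/2 .
$$
Together with \eqref{amgm} and Proposition \ref{barycenter}(3), this gives
\begin{equation}\label{outside}
J(w)\leq\tfrac14\quad\text{on }\{s\leq4\}.
\end{equation}

We define the set on which $w$ is roughly isometric, and the set on which the force acts:
\begin{gather*}
G_w=\{s>5,\ F\geq n-1,\ \tfrac12\leq\sigma_n(du)\leq\sigma_1(du)\leq2\},\\
\mathcal A=\{s\geq4,\ \omega>0\}.
\end{gather*}

\begin{prop}\label{volume}
We have
$$
|\deg f|\Vol(M)+c\Big(\Vol(X\setminus G_w)+\int_{G_w}|\tau(w)|\Big)\leq\Vol(X)+Cn^{-20}\Vol(\mathcal A).
$$
\end{prop}

\begin{proof}
Let $\Omega=\{s\geq4\}$. On this set $w=u$, and $t:=F-n\leq1$. Put
$$
\theta(t)=\frac{(e^t-\epsilon)_+}{1-\epsilon},\qquad\epsilon=e^{-3n/4}.
$$
Then $t\theta(t)\geq te^t$ for all $t$. Also $\theta\leq3$ for $t\leq1$, and $\theta\geq\frac13$ for $t\geq-1$.

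Let $\Theta$ be the primitive of $\theta$ that vanishes for $t\leq-3n/4$. It is convex and nondecreasing. By Lemma \ref{collar}, the function $\Theta(F-n)$ on $\Omega$ vanishes on $\{4\leq s\leq5\}$, and we extend it by zero to $X$. On $\Omega$ its Laplacian is at least $\theta(t)$ times the right side of \eqref{laplaceF}. Integrating and dividing by $2\lambda\leq3n$, we obtain
\begin{equation}\label{integrated}
\int_\Omega te^t+\frac1{90}\int_{G_w}k\leq Cn^{-20}\Vol(\mathcal A).
\end{equation}

By \eqref{amgm}, $J(u)\leq e^t\leq1+te^t$ on $\Omega$. We claim that
$$
J(u)\leq1+te^t-\tfrac1{20}\quad\text{on }\Omega\setminus G_w.
$$
If $t<-1$, then $1+te^t-e^t\geq1-2/e$, which suffices. If $t\geq-1$, then $s>5$ by Lemma \ref{collar}, so some $\sigma_i$ lies outside $[\frac12,2]$. In that case \eqref{amgm} gives $e^t-J(u)\geq e^{-1}(1-e^{-0.19})>\frac1{20}$. This proves the claim.

Combining it with \eqref{outside}, we get
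$$
|\deg f|\Vol(M)\leq\int_XJ(w)\leq\Vol(X)-\tfrac1{20}\Vol(X\setminus G_w)+\int_\Omega te^t .
$$
The proposition now follows from \eqref{integrated}, because $|\tau(w)|=kd\leq Ck$ on $G_w$.
\end{proof}

\section{Improvement by iteration}

Proposition \ref{volume} already gives \eqref{maininequality} up to a factor $1+Cn^{-20}$. To remove this factor, we show that $\mathcal A$ is small whenever $v$ and $w$ are both nearly harmonic and roughly isometric on most of $X$. We can afford to lose several powers of $n$ in doing so.

\begin{defi}\label{admissible}
An admissible triple $(v,\chi,G)$ consists of a $C^3$ map $v$, a smooth function $\chi:X\to[0,1]$ and a Borel set $G\subset X$, such that
\begin{enumerate}
\item $|dv|^2+|\tau(v)|+|\nabla\chi|^2+|\Delta\chi|\leq n^2$ on the support of $\chi$;
\item $\chi=1$ near $G$, and the singular values of $dv$ lie in $[\frac12,2]$ on $G$.
\end{enumerate}
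Its defect is
$$
\B(v)=\Vol(X\setminus G)+\int_G|\tau(v)| .
$$
\end{defi}

Admissible triples exist, since we may take any smooth map $v$ with $\chi=0$ and $G=\emptyset$.

Given an admissible triple $(v,\chi_v,G_v)$, apply \S3 to $v$. Let $\chi_w$ be a cut-off function of $s$ that vanishes for $s\leq4$ and equals $1$ for $s\geq5$. By Propositions \ref{barycenter} and \ref{existence}, the triple $(w,\chi_w,G_w)$ is again admissible.

\begin{lemm}\label{close}
There is a set $Z\subset X$ with $\Vol(Z)\leq2n^2\B(v)$, outside of which $d(\bar v,v)\leq2\rho$ and $s\geq9$.
\end{lemm}

\begin{proof}
Let $h=1$ on $X\setminus G_v$ and $h=|\tau(v)|$ on $G_v$, and put $\beta=n\int_0^{2/n}P_th\,dt$. The heat flow on $X$ preserves integrals, so $\int_X\beta=2\B(v)$. We take $Z=\{\beta>n^{-2}\}$.

Fix $x\in\tilde X$ with $\beta(x)\leq n^{-2}$. With $R=200b$, define functions on $\tilde X$ by
$$
\varrho(z)=\varrho_{v(x)}(v(z)),\qquad\Phi=\chi_v\,\frac{R\varrho}{R+\varrho}.
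$$
The function $r\mapsto Rr/(R+r)$ is concave and bounded by $R$, and its slope lies in $(0,1]$. On $G_v$ we therefore have
$$
\Delta\Phi\leq b|dv|^2+|\tau(v)|\leq4bn+h.
$$
Elsewhere $\Delta\Phi\leq Cn^2$, by Definition \ref{admissible}(1). So $\Delta\Phi\leq4bn+Cn^2h$ everywhere.

The function $\Phi$ is bounded together with its gradient and Laplacian, and $\Phi(x)=0$. Hence, for $t\leq2/n$,
$$
P_t\Phi(x)=\int_0^tP_r\Delta\Phi(x)\,dr\leq8b+Cn\beta(x)\leq9b .
$$
On $G_v\cap\{\varrho\geq R\}$ we have $\Phi\geq R/2$, so $\E_x$ gives this set mass at most $\frac9{100}$. It gives the complement of $G_v$ mass at most $\beta(x)\leq\frac1{100}$. Since $\varrho<R$ implies $d(v(z),v(x))\leq R+1=\rho$, Proposition \ref{barycenter}(4) applies.
\end{proof}

\begin{lemm}\label{active}
We have $\Vol(\mathcal A)\leq Cn^3\big(\B(v)+\B(w)\big)$.
\end{lemm}

\begin{proof}
Let $Z'=Z\cup(X\setminus G_v)\cup(X\setminus G_w)$. Then
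$$
\Vol(Z')\leq3n^2\big(\B(v)+\B(w)\big).
$$
Outside $Z'$ we have $w=u$, $\delta=\delta_0$ and $d(\bar v,v)\leq2\rho$. Together with Proposition \ref{existence}, this gives $\psi(w,v)\leq C_2$ there, for some $C_2=C_2(b)$. At points of $\mathcal A\setminus Z'$ we have $d(w,\bar v)>2\rho+1$. Thus $\mathcal A\setminus Z'$ is contained in
$$
\mathcal D=\{d(w,v)>1\}\setminus Z'.
$$

Let $\vartheta$ be a smooth nondecreasing function with $\vartheta(r)=r$ for $r\leq C_2+1$ and $\vartheta$ constant for $r\geq C_2+2$. Put
$$
\Phi=\chi_v\chi_w\,\vartheta(\psi(w,v)).
$$
Near each point outside $Z'$ we have $\Phi=\psi(w,v)$. At such a point the singular values of $dw$ are at least $\frac12$, so $\sum_i|dw(e_i)^\perp|^2\geq(n-1)/4$. By \eqref{hesspsi},
$$
\Delta\Phi\geq cn\,1_{\mathcal D}-C\big(|\tau(v)|+|\tau(w)|\big)\quad\text{on }X\setminus Z'.
$$
On $Z'$ we have $\Delta\Phi\geq-Cn^2$. This follows from Definition \ref{admissible}(1) and the convexity of $\psi$, because $d(w,v)\leq C$ wherever $\vartheta$ is not locally constant.

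Since $\int_X\Delta\Phi=0$, we conclude that
$$
cn\Vol(\mathcal D)\leq C\big(\B(v)+\B(w)\big)+Cn^2\Vol(Z').
$$
The lemma follows.
\end{proof}

Inserting Lemma \ref{active} into Proposition \ref{volume}, and absorbing the error for large $n$, we obtain the following.

\begin{prop}\label{improvement}
There is $c_0=c_0(b)>0$ such that, for every admissible triple $(v,\chi_v,G_v)$, the admissible triple $(w,\chi_w,G_w)$ satisfies
$$
|\deg f|\Vol(M)+2c_0\B(w)\leq\Vol(X)+c_0\B(v).
$$
\end{prop}

\section{Volume comparison and rigidity theorems}

We can now prove the results stated in the introduction. By Lemma \ref{symmetric}, Theorem \ref{main} follows from Theorem \ref{general}.

\begin{proof}[Proof of Theorem \ref{general}]
Let $\B_*$ be the infimum of the defects of all admissible triples, so that $0\leq\B_*\leq\Vol(X)$. Choose triples with $\B(v_j)\to\B_*$, and let $w_j$ be the corresponding new maps. Since $\B(w_j)\geq\B_*$, Proposition \ref{improvement} gives
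$$
|\deg f|\Vol(M)+c_0\B_*\leq\Vol(X).
$$
This proves \eqref{maininequality}.

Equality clearly holds if $f$ is homotopic to a Riemannian covering. Suppose conversely that equality holds. Then $\B_*=0$, and Proposition \ref{improvement} shows that $\B(w_j)\to0$. Let $s_j$ be the function $s$ associated with $v_j$.

We claim that $s_j>4$ on $X$ for large $j$. The set $G_{w_j}$ is not empty, so $s_j>5$ somewhere. If the claim fails, then by connectedness $s_j=4$ at some point. By Proposition \ref{barycenter}(1), a ball of radius $c/\sqrt n$ about this point lies in $\{3\leq s_j\leq5\}$, and hence in $X\setminus G_{w_j}$. On the compact manifold $X$ the volumes of such balls have a positive lower bound. This contradicts $\B(w_j)\to0$, and the claim follows.

By Proposition \ref{existence}, $|dw_j|$ and $|\tau(w_j)|$ are therefore bounded on $X$ uniformly in $j$. It follows that $\int_X|\tau(w_j)|\to0$. By $W^{2,p}$ estimates, a subsequence of the induced maps $X\to M$ converges in $C^1$ to a harmonic map $w_\infty$ homotopic to $f$. Since $\Vol(X\setminus G_{w_j})\to0$, all singular values of $dw_\infty$ lie in $[\frac12,2]$.

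Lemma \ref{bochner} now gives $\Delta F(w_\infty)\geq2\lambda(F(w_\infty)-n)$. So $F(w_\infty)\leq n$ by the maximum principle, and $J(w_\infty)\leq1$. On the other hand,
$$
\int_XJ(w_\infty)\geq|\deg f|\Vol(M)=\Vol(X).
$$
Hence $J(w_\infty)=1$, and \eqref{amgm} forces every singular value to equal $1$. Thus $w_\infty$ is a local isometry, and so it is a Riemannian covering.
\end{proof}

\begin{proof}[Proof of Corollary \ref{noncompact}]
By Borel's theorem \cite{Bo}, $Y$ has a closed oriented quotient. Its fundamental group is residually finite, so some finite cover $M$ contains an isometric copy of a neighborhood of $B$. Replace $B\subset M$ by $\Omega$. This gives a closed oriented manifold $X'$ with $\Ric\geq-\lambda g$.

Since $B$ is contractible, the identity outside $\Omega$ extends to a map $X'\to M$ of degree one. Theorem \ref{main} gives $\Vol(X')\geq\Vol(M)$, that is, $\Vol(\Omega)\geq\Vol(B)$.

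If equality holds, then $X'$ is locally isometric to $Y$, and so is $X$. Hence $X=Y/\Gamma$ for some group $\Gamma$ acting freely. The set $X\setminus\Omega$ is simply connected. Its lifts to $Y$ are therefore pairwise disjoint, and each is the image of $Y\setminus B$ under an isometry of $Y$. Any two exteriors of balls in $Y$ intersect, so $\Gamma$ is trivial.
\end{proof}

\end{document}
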